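\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\gmg}{\Gamma\backslash G}
\newcommand{\vre}{\varepsilon}

\begin{document}
\title{Lattice orbits in the plane at small scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in $\SL(2,\R)$. We count the points $\gamma u$,
$\|\gamma\|\le T$, in discs which shrink with $T$. When $\Gamma$ is
cocompact, every orbit has asymptotically the expected number of points in
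every disc whose radius is large compared with $T^{-1/4}$. The exponent
previously available was at most $1/126$ and depended on the spectral gap.
For non-uniform lattices we prove the same formula under explicit
diophantine conditions, and show that every dense orbit approximates every
nonzero point with exponent $1/3$. For $\SL(2,\Z)$ and slopes of
irrationality exponent at least $5$, we determine the worst-case uniform
exponent. The counting theorem is proved by an incidence estimate for the
crossings of two long horocycles.
\end{abstract}

\maketitle

\section{Introduction, statement of the results}

An equidistribution theorem tells us how often an orbit visits a fixed set.
It says much less about how fine a net is formed by a finite piece of the
orbit, especially if no initial point and no target may be discarded. We
study this question for a lattice $\Gamma$ in $G=\SL(2,\R)$ acting on
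$\PP=\R^2\smallsetminus\{0\}$.

Fix a norm $\|\cdot\|$ on $2\times2$ matrices and let
$\Gamma_T=\{\gamma\in\Gamma:\|\gamma\|\le T\}$. Following \cite{MW}, we call
$\Gamma_Tu$ a cloud. For $u,w\in\PP$ and $B\subset\PP$ put
\[
N_u(T,B)=\#\{\gamma\in\Gamma_T:\gamma u\in B\},\qquad
w\star u=\left\|\begin{bmatrix}-u_2w_1&u_1w_1\\-u_2w_2&u_1w_2\end{bmatrix}\right\|.
\]
Let $V$ be the covolume of $\Gamma$, normalized as in \S\ref{sec:setup}. By
work of Ledrappier \cite{Le}, Nogueira \cite{No} and Gorodnik and Weiss
\cite{GW}, if $\Gamma u$ is dense and $B\subset\PP$ is a fixed closed disc,
then
\begin{equation}\label{eq:led}
N_u(T,B)\sim\frac{2T}{V}\int_B\frac{dw}{w\star u}\qquad(T\to\infty).
\end{equation}

Maucourant and Weiss \cite{MW} made this effective, and deduced results on
shrinking targets. For cocompact $\Gamma$ their estimate shows that the
cloud comes within $O(T^{-\delta_\Gamma/63})$ of any given point. Here
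$\delta_\Gamma\le1/2$ is governed by the spectral gap, and can be
arbitrarily small. For $\SL(2,\Z)$, Laurent and Nogueira \cite{LN} obtained
much better approximation exponents by an explicit construction with
unipotent elements, and asked for an extension to other lattices. Such a
construction gives no asymptotic formula, and a cocompact lattice has no
nontrivial unipotents. Kelmer \cite{Ke} treated all lattices, but his lower
bounds concern almost every $u$ and again involve the spectral gap; see
also \cite{GGN}.

Our main result holds for all initial points and all targets, with one
exponent for all lattices. We write $B(v,r)$ for the closed Euclidean disc.

\begin{thm}\label{thm:cocompact}
For a cocompact lattice $\Gamma$ there is $\delta>0$ with the following
property. For each compact $\Omega\subset\PP$ there is $C>0$ such that if
$u\in\Omega$, $B=B(v,r)\subset\Omega$, $r\le1$ and $Tr^4\ge C$, then
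\[
\left|N_u(T,B)-\frac{2T}{V}\int_B\frac{dw}{w\star u}\right|
\le C\,Tr^2\,(Tr^4)^{-\delta}.
\]
\end{thm}

Thus \eqref{eq:led} holds uniformly as $rT^{1/4}\to\infty$. In particular:

\begin{cor}\label{cor:cocompact}
Let $\Gamma$ be cocompact.
\begin{enumerate}
\item For all $u,v\in\PP$ there is $C$ such that for every large $T$, some
$\gamma\in\Gamma_T$ satisfies $|\gamma u-v|\le CT^{-1/4}$.
\item There is $C$ such that every horocycle arc of length $T\ge1$ is
$CT^{-1/4}$-dense in $\gmg$.
\end{enumerate}
\end{cor}

\begin{remark}
\begin{enumerate}
\item The spectral gap affects only $\delta$ and the constants. A similar
independence is known for twisted horocycle integrals \cite{FFT}.
\item A cloud has $O(T)$ points in $\Omega$, so the exponent in
Theorem~\ref{thm:cocompact} cannot exceed $1/2$. We expect $1/2$ to be the
true threshold, and we do not prove this. The value $1/4$ comes from
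detecting a relative change $X^{-1/3}$ in a matrix entry, among $X$ lattice
elements. This is the same resolution as in Selberg's error term
$O(X^{2/3})$ for the hyperbolic circle problem \cite[Ch.~12]{Iw}.
\end{enumerate}
\end{remark}

For a non-uniform lattice, the cusps have to be taken into account at both
$u$ and $v$. Let $\Psi(u)\in G$ have columns $u$ and $(-u_2,u_1)/|u|^2$, and
let $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. With $d$ the hyperbolic
distance on $\Gamma\backslash\mathbb H$, define
\[
\xi(g)=e^{d(\Gamma gi,\,\Gamma i)},\qquad \zeta(g)=\xi(g)\log(e\,\xi(g)).
\]
We write $\xi(u,T)$ and $\zeta(u,T)$ for the values at $g=\Psi(u)a_{\log T}$.

\begin{thm}\label{thm:general}
For any lattice $\Gamma$ there is $\delta>0$ with the following property.
For each compact $\Omega\subset\PP$ there is $C>0$ such that if
$u\in\Omega$, $B=B(v,r)\subset\Omega$, $r\le1\le T$ and
\[
Q:=\frac{Tr^4}{\zeta(u,T)\,\zeta(v,1/r)}\ge C,
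\]
then
\[
\left|N_u(T,B)-\frac{2T}{V}\int_B\frac{dw}{w\star u}\right|
\le C\,Tr^2\,Q^{-\delta}.
\]
\end{thm}

For $\beta\ge2$, call $u$ \emph{$\beta$-diophantine} if
$\xi(u,T)=O(T^{1-2/\beta})$ for $T\ge1$. For $\SL(2,\Z)$ this is the usual
condition $|z-p/q|\ge cq^{-\beta}$ on the slope $z$; see \S\ref{sec:dioph}.
Since $\xi(v,1/r)=O(1/r)$ for all $v\in\Omega$, we obtain at once:

\begin{cor}
If $u$ is $\beta$-diophantine and $\alpha<\frac2{5\beta}$, then
\eqref{eq:led} holds uniformly for discs in $\Omega$ of radius between
$T^{-\alpha}$ and $1$. For discs centered at a fixed $\beta'$-diophantine
point it suffices that $\alpha<\frac{2\beta'}{\beta(5\beta'-2)}$.
\end{cor}

If we only want one point of the cloud in the disc, unipotent elements let
us replace $r^4$ by $r^3$.

\begin{thm}\label{thm:targets}
Let $\Gamma$ be a non-uniform lattice and $u,v\in\PP$. The following hold
with a constant $C$ independent of $T$, $r$ and $\gamma$.
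\begin{enumerate}
\item If $0<r\le1$ and $Tr^3\ge\xi(u,T)\,\xi(v,1/r)$, some
$\gamma\in\Gamma_{CT}$ satisfies $|\gamma u-v|\le Cr$. In particular, if $u$
is $\beta$-diophantine then $\Gamma_Tu$ meets $B(v,CT^{-1/(2\beta)})$ for
all large $T$.
\item If $\Gamma u$ is dense, infinitely many $\gamma\in\Gamma$ satisfy
$|\gamma u-v|\le C\|\gamma\|^{-1/3}$.
\item If $\Gamma=\SL(2,\Z)$, $u$ is $\beta$-diophantine and
$\alpha<1/\max(\beta,5)$, then $\Gamma_Tu$ meets $B(v,T^{-\alpha})$ for all
large $T$.
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item For $\SL(2,\Z)$, statement (2) is due to Laurent and Nogueira
\cite[Thm.~1]{LN}, and our proof builds on their construction. For this
lattice, the uniform exponents known for all targets were
$\frac1{72\beta}$ in \cite{MW} and $\frac1{4(\beta-1)}$ in
\cite[Thm.~2]{LN}.
\item Let the slope of $u$ have irrationality exponent $\beta$. By
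\cite[Thm.~2]{LN}, if $v$ has rational slope then the supremum of the
$\alpha$ for which the conclusion of (3) holds is $1/\beta$. So (3) is
optimal for $\beta\ge5$: the minimum over all targets of the uniform
exponent is exactly $1/\beta$.
\end{enumerate}
\end{remark}

In \cite{MW} a small disc becomes a test function of large Sobolev norm,
which is integrated along one horocycle. We regard the disc as a piece of a
second horocycle, and use the geodesic flow to make both horocycles long.
Locally each of them is a finite set in the plane, and their crossings are
incidences between points and lines. We treat these by the Fourier method
of Falconer \cite{Fa} and Mattila and Sj\"olin \cite{MS} for distance sets;
see \cite{EIT,GSW} for related incidence estimates and \cite{DZ} for the
same oscillatory kernel on hyperbolic surfaces. The method needs only an
upper bound for the number of close pairs in each set. The main observation
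is that a bound of the expected order holds for \emph{every} horocycle
(Lemma~\ref{lem:pairs}). Mixing is needed only at a much coarser scale.

\subsection{Notation}
We write $A\ll B$ or $A=O(B)$ for $|A|\le CB$, and $A\asymp B$ for
$A\ll B\ll A$. Unless stated otherwise, $C$ depends only on $\Gamma$,
$\Omega$, the norm and fixed bump functions. The Euclidean norm is
$|\cdot|$, the standard basis is $e_1,e_2$, and $x\wedge y=x_1y_2-x_2y_1$.

\section{Crossings of two horocycles}

\subsection{The setup}\label{sec:setup}
Put
\[
h_s=\begin{bmatrix}1&s\\0&1\end{bmatrix},\qquad
\omega_c=\begin{bmatrix}0&-1/c\\c&0\end{bmatrix}.
\]
Haar measure is normalized by $dg=dw\,ds$ for $g=\Psi(w)h_s$, and $V$ is the
measure of $\gmg$. An element of $G$ with lower left entry $c\neq0$ has a
unique expression
\begin{equation}\label{eq:bruhat}
h_{s_2}\omega_ch_{-s_1}=
\begin{bmatrix}cs_2&-1/c-cs_1s_2\\c&-cs_1\end{bmatrix}.
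\end{equation}
The first column shows that $dg=|c|\,dc\,ds_1\,ds_2$ in these coordinates.

The triangle inequality gives
\begin{equation}\label{eq:height}
\xi(gy)\le e^{d(i,yi)}\xi(g),\qquad \xi(ga_t)\le e^{|t|}\xi(g).
\end{equation}
In particular $\xi$ and $\zeta$ change by bounded factors under bounded
right translations.

\subsection{The counting function}
Given $g_1,g_2\in G$, let $c(\gamma),s_1(\gamma),s_2(\gamma)$ be the
coordinates \eqref{eq:bruhat} of $g_2^{-1}\gamma g_1$. For $L_1,L_2>0$ and a
Borel function $W\ge0$ on $(0,\infty)$, define
\[
\NN_{L_1,L_2}(W)=
\sum_{\substack{\gamma\in\Gamma,\ c(\gamma)>0\\
|s_1(\gamma)|\le L_1,\ |s_2(\gamma)|\le L_2}}W(c(\gamma)).
\]
When $W$ is the indicator of an interval $J$ we write $\NN_{L_1,L_2}(J)$.
For $c_0>0$ put
\[
\zeta_j=\zeta(g_ja_{\log L_j}),\qquad
Z=\frac{c_0^2L_1L_2}{\zeta_1\zeta_2}.
\]

\begin{prop}\label{prop:main}
There are $C,\kappa>0$, depending only on $\Gamma$, such that if
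$0<\rho\le1/C$ and $Z\rho^3\ge C$, then
\[
\NN_{L_1,L_2}([c_0,c_0e^\rho])
=\frac{4c_0^2L_1L_2\,\rho}{V}\Bigl(1+O\bigl(\rho+(Z\rho^3)^{-\kappa}\bigr)\Bigr).
\]
\end{prop}

The proof is completed in \S\ref{sec:effective}.

\subsection{Renormalization}\label{sec:renorm}
Replacing $g_j$ by $g_ja_{t_j}$, $j=1,2$, multiplies $s_j(\gamma)$ by
$e^{-t_j}$ and $c(\gamma)$ by $e^{(t_1+t_2)/2}$. If we rescale $L_j$ and
$c_0$ in the same way, then $\zeta_1,\zeta_2,Z$ and both sides of
Proposition~\ref{prop:main} are unchanged. We may therefore prescribe $L_1$
and $L_2$ freely.

\subsection{A lattice point bound}

\begin{lem}\label{lem:count}
For $g\in G$ and $R\ge1$,
\[
\#\{\gamma\in\Gamma:\|g^{-1}\gamma g\|\le R\}\ll R^2+R\,\xi(g).
\]
\end{lem}

\begin{proof}
For bounded $\xi(g)$ this follows by comparing volumes. Otherwise $\Gamma g$
lies in one of finitely many cusps. After conjugating $\Gamma$, and
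multiplying $g$ by an element of $\Gamma$ on the left and a rotation on the
right, we may assume that $h_1\in\Gamma$ and $g=h_xa_{\log y}$ with
$1\le y\asymp\xi(g)$. Write
$h_{-x}\gamma h_x=\left[\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right]$.
The norm condition gives
\[
|a|,|d|\ll R,\qquad |b|\ll Ry,\qquad |c|\ll R/y .
\]
There are $O(Ry)$ such elements with $c=0$. The others have $|c|\gg1$, and
there are $O(D^2)$ double cosets of $\{h_n:n\in\Z\}$ with $0<|c|\le D$
\cite[Ch.~2]{Iw}.

In a double coset with $|c|\asymp D$, the entries $a,d$ determine $\gamma$
and run over progressions of difference $|c|$. Also $|ad|=|1+bc|\ll RyD$.
With $A=R/D\gg1$, the number of pairs $(a,d)$ is therefore
\[
\ll A+\sum_{1\le n\ll A}\min(A,Ay/n)\ll A^{3/2}y^{1/2}.
\]
The sum of $D^2(R/D)^{3/2}y^{1/2}$ over dyadic $D\ll R/y$ is $O(R^2)$.
\end{proof}

\section{From the homogeneous space to the plane}

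Let $\phi_1,\phi_2\ge0$ be smooth and compactly supported on $G$. For
$g\in G$ and $j=1,2$, define a finite measure on $\PP$ by
\[
\nu_j^g=\sum_{\gamma\in\Gamma}
\left(\int_{-L_j}^{L_j}\phi_j(g^{-1}\gamma g_jh_s)\,ds\right)
\delta_{g^{-1}\gamma g_je_1}.
\]
It depends only on $\Gamma g$, and its atoms record the strands of the
$j$-th horocycle passing near $\Gamma g$. Its total mass is denoted by
$|\nu_j^g|$. Unfolding one of the two sums over $\Gamma$ gives, for any
Borel $F\ge0$,
\begin{multline}\label{eq:unfold}
\int_{\gmg}\iint F(p,q)\,d\nu_1^g(p)\,d\nu_2^g(q)\,dg\\
=\sum_{\gamma\in\Gamma}\int_{-L_1}^{L_1}\int_{-L_2}^{L_2}\int_G
\phi_1(yM)\phi_2(y)F(yMe_1,ye_1)\,dy\,ds_2\,ds_1,
\end{multline}
where $M=h_{-s_2}g_2^{-1}\gamma g_1h_{s_1}$.

\subsection{Close pairs}
For a measure $\nu$ on the plane let
\[
\EE(\nu,r)=(\nu\times\nu)\{(p,q):|p-q|\le r\}.
\]

\begin{lem}\label{lem:pairs}
If $L_j\ge1$ and $0<r\le1$, then
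\[
\int_{\gmg}\EE(\nu_j^g,r)\,dg\ll L_j^2r^2+L_j\zeta_j,\qquad
\int_{\gmg}|\nu_j^g|^2\,dg\ll L_j^2+L_j\zeta_j,
\]
with constants depending only on $\Gamma$ and $\phi_j$.
\end{lem}

\begin{proof}
Write $L=L_j$ and $\xi=\xi(g_ja_{\log L})$. Apply \eqref{eq:unfold} to two
copies of $\nu_j^g$. The integrand vanishes unless
\begin{equation}\label{eq:close}
\|M\|\ll1,\qquad |Me_1-e_1|\ll r.
\end{equation}
Let $g_j^{-1}\gamma g_j$ have first column $(a,c)$, so that
$Me_1=(a-s_2c,c)$. Then \eqref{eq:close} forces $|c|\ll r$, and confines
$s_2$ to a set of measure $O(\min(L,r/|c|))$. Once $s_2$ is fixed, the
condition $\|M\|\ll1$ confines $s_1$ to an interval of bounded length. Hence
$\gamma$ contributes $O(\min(L,r/|c|))$.

If $\gamma$ contributes at all, then
\[
(g_ja_{\log L})^{-1}\gamma\,(g_ja_{\log L})
=h_{s_2/L}\begin{bmatrix}M_{11}&M_{12}/L\\Lc&M_{22}\end{bmatrix}h_{-s_1/L}
\]
has norm $O(1+L|c|)$. By Lemma~\ref{lem:count}, for $R\ge1$ there are
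$O(R^2+R\xi)$ contributing elements with $L|c|\le R$. Summing over dyadic
$R$, we bound the first integral by a constant times
\[
L\xi+\sum_{1\le R\ll Lr}\frac{Lr}{R}(R^2+R\xi)
\ll L\xi+L^2r^2+Lr\,\xi\log(2+Lr).
\]
The last term is $O(L\zeta_j)$ if $Lr\le\xi^2$, and $O(L^2r^2)$ otherwise.
This proves the first estimate. The second follows because all $\nu_j^g$ are
supported in one compact set, so that $|\nu_j^g|^2\ll\EE(\nu_j^g,1)$.
\end{proof}

\subsection{Crossings as incidences}
For small $\eta>0$ let $\varphi_\eta$ be a smooth probability density on
$G$, positive at the identity and supported within $\eta$ of it, whose
derivatives of order $\ell$ are $O_\ell(\eta^{-3-\ell})$. Given $c_0\ge1$,
take
\begin{equation}\label{eq:bumps}
\phi_1(y)=\varphi_\eta(\omega_{c_0}^{-1}y),\qquad\phi_2=\varphi_\eta .
\end{equation}

\begin{lem}\label{lem:cross}
There are $A=O(\eta)$ and a smooth function $m\ge0$ on $(0,\infty)$,
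depending only on $\eta$ and $c_0$, with the following properties. The
support of $m$ lies in $\{|\log(c/c_0)|\le A\}$, we have $m(c_0)>0$ and
$\int m(c)\,c\,dc=1$, and for $W\ge0$ and $L_1,L_2>A$,
\[
\NN_{L_1-A,L_2-A}(mW)\le
\int_{\gmg}\iint W(q\wedge p)\,d\nu_1^g(p)\,d\nu_2^g(q)\,dg
\le\NN_{L_1+A,L_2+A}(mW).
\]
\end{lem}

\begin{proof}
The function $\Phi(M)=\int_G\phi_1(yM)\phi_2(y)\,dy$ is a smooth probability
density, positive at $\omega_{c_0}$. On its support
$M=\omega_{c_0}+O(\eta c_0)$, so the coordinates \eqref{eq:bruhat} of $M$
satisfy $s_1,s_2,\log(c/c_0)=O(\eta)$. Define
\[
m(c)=\iint\Phi(h_{s_2}\omega_ch_{-s_1})\,ds_1\,ds_2 .
\]
The stated properties of $m$ follow. In \eqref{eq:unfold} we have
$ye_1\wedge yMe_1=c(\gamma)$, and $M$ has coordinates $c(\gamma)$ and
$s_j(\gamma)-s_j$. So the term indexed by $\gamma$ is at most
$(mW)(c(\gamma))$. It equals this value if $|s_j(\gamma)|\le L_j-A$ for both
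$j$, and vanishes if $|s_j(\gamma)|>L_j+A$ for some $j$.
\end{proof}

\section{The incidence estimate}

We use H\"ormander's theorem \cite{Ho} in the following form. Let $S$ be a
smooth real function near a compact square in $\R^2$, with
$\partial_1\partial_2S\ne0$, and let $b$ be smooth and supported in the
square. For $|\lambda|\ge1$, the operator with kernel $be^{i\lambda S}$ has
norm $O(|\lambda|^{-1/2})$ on $L^2(\R)$. The constant depends only on $S$,
the square, and bounds for finitely many derivatives of $b$.

\begin{lem}\label{lem:incidence}
Let $\nu_1,\nu_2$ be finite measures on $B(e_2,\frac1{10})$ and
$B(e_1,\frac1{10})$ respectively, and let
$I(\lambda)=\iint(q\wedge p)^{i\lambda}\,d\nu_1(p)\,d\nu_2(q)$. Then for
$k\ge1$,
\[
\int_{k\le|\lambda|\le2k}|I(\lambda)|\,d\lambda
\ll k^{3/2}\,\EE(\nu_1,1/k)^{1/2}\,\EE(\nu_2,1/k)^{1/2}.
\]
\end{lem}

\begin{proof}
Use the bi-Lipschitz coordinates $p=e^{\tau_1}(\theta_1,1)$ and
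$q=e^{\tau_2}(1,\theta_2)$. Then $|\theta_j|\le\frac14$ and
$q\wedge p=e^{\tau_1+\tau_2}(1-\theta_1\theta_2)$. Fix a smooth $\chi$
supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$,
and put
\[
K_\lambda(t_1,t_2)=(1-k^{-1}\partial_1)(1-k^{-1}\partial_2)
\bigl[\chi(t_1)\chi(t_2)(1-t_1t_2)^{i\lambda}\bigr].
\]
Every $f\in C^1_c(\R)$ satisfies
$f(\theta)=\int_\theta^\infty ke^{-k(t-\theta)}(f-k^{-1}f')(t)\,dt$.
Applying this in each variable gives
\[
I(\lambda)=\iint K_\lambda(t_1,t_2)f_{1,\lambda}(t_1)f_{2,\lambda}(t_2)\,dt_1\,dt_2,
\]
where
\[
f_{j,\lambda}(t)=\int_{\theta_j<t}ke^{-k(t-\theta_j)}e^{i\lambda\tau_j}\,d\nu_j .
\]
For $k\le|\lambda|\le2k$ we have $K_\lambda=be^{i\lambda S}$, where
$S=\log(1-t_1t_2)$ and each derivative of $b$ is bounded independently of
$k$ and $\lambda$. Since $\partial_1\partial_2S=-(1-t_1t_2)^{-2}$,
H\"ormander's theorem yields
\begin{equation}\label{eq:horm}
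|I(\lambda)|\ll k^{-1/2}\|f_{1,\lambda}\|_2\|f_{2,\lambda}\|_2 .
\end{equation}

Expanding the square, we find
\[
\|f_{j,\lambda}\|_2^2=\frac k2\iint
e^{i\lambda(\tau-\tau')}e^{-k|\theta-\theta'|}\,d\nu_j\,d\nu_j ,
\]
and hence
\[
\int_\R\frac{\|f_{j,\lambda}\|_2^2}{1+\lambda^2/k^2}\,d\lambda
=\frac{\pi k^2}2\iint e^{-k|\tau-\tau'|-k|\theta-\theta'|}\,d\nu_j\,d\nu_j
\ll k^2\,\EE(\nu_j,1/k).
\]
For the last step, cut the plane into squares $U$ of diameter $1/k$ and use
$2\nu_j(U)\nu_j(U')\le\nu_j(U)^2+\nu_j(U')^2$. The lemma follows from
\eqref{eq:horm} and the Cauchy--Schwarz inequality in $\lambda$.
\end{proof}

\section{Effective equidistribution}\label{sec:effective}

\subsection{Long intervals}
We need the decay of matrix coefficients (see \cite{Ra} and
\cite[\S2.4]{KM}): for each lattice there are $0<\kappa_0\le1$ and $\ell$
such that
\begin{equation}\label{eq:mixing}
\int_{\gmg}F_1(gy)F_2(g)\,dg
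=\frac1V\int F_1\int F_2+O\bigl(\|y\|^{-\kappa_0}\|F_1\|_{2,\ell}\|F_2\|_{2,\ell}\bigr)
\end{equation}
for $y\in G$ and $F_1,F_2\in C_c^\infty(\gmg)$. Here $\|\cdot\|_{2,\ell}$ is
the $L^2$ Sobolev norm of order $\ell$. The next lemma is a version of
Margulis's method of counting by mixing; see \cite{EM}.

\begin{lem}\label{lem:coarse}
Let $\kappa_1=\kappa_0/(14+4\ell)$. If $Z$ is large and $0<\rho\le1$, then
\[
\NN_{L_1,L_2}([c_0,c_0e^\rho])
=\frac{4c_0^2L_1L_2}{V}\bigl(\rho+O(\rho^2+Z^{-\kappa_1})\bigr).
\]
\end{lem}

\begin{proof}
By \S\ref{sec:renorm} we may assume $L_j=10\zeta_j$, so that
$c_0=Z^{1/2}/10$. Use \eqref{eq:bumps} with $\eta=Z^{-\kappa_1}$, and let
\[
F_j(g)=\sum_{\gamma\in\Gamma}\int_{-L_j}^{L_j}\varphi_\eta(g^{-1}\gamma g_jh_s)\,ds .
\]
Then $|\nu_1^g|=F_1(g\omega_{c_0})$, $|\nu_2^g|=F_2(g)$ and $\int F_j=2L_j$.
The derivatives of $\varphi_\eta$ of order at most $\ell$ are dominated by
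$\eta^{-3-\ell}$ times a fixed bump function. Lemma~\ref{lem:pairs}, applied
to that function, gives $\|F_j\|_{2,\ell}\ll\eta^{-3-\ell}L_j$. By
\eqref{eq:mixing} and the choice of $\kappa_1$,
\[
\int_{\gmg}|\nu_1^g|\,|\nu_2^g|\,dg=\frac{4L_1L_2}V(1+O(\eta)).
\]
This computation used only $1\le L_j\asymp\zeta_j$, so it also applies to
the lengths $L_j\pm A$. Lemma~\ref{lem:cross} with $W=1$ now gives
\[
\NN_{L_1,L_2}(m)=\frac{4L_1L_2}V(1+O(\eta)).
\]
For $-1\le\tau\le2$ we repeat the argument with
$(g_1a_{-2\tau},e^{2\tau}L_1)$ in place of $(g_1,L_1)$, keeping $c_0$, $\eta$
and hence $m$. In the original coordinates the result is
\[
\NN_{L_1,L_2}\bigl(m(e^{-\tau}\,\cdot\,)\bigr)=\frac{4e^{2\tau}L_1L_2}V(1+O(\eta)).
\]
The function $\tau\mapsto m(e^{-\tau}c)$ is supported within $A$ of
$\log(c/c_0)$ and has integral $c_0^{-2}(1+O(\eta))$. Integrating over
$[-A,\rho+A]$ gives the required upper bound. Integrating over $[A,\rho-A]$
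gives the lower bound, which is trivial if this interval is empty.
\end{proof}

\subsection{Short intervals}

\begin{proof}[Proof of Proposition \ref{prop:main}]
This time we normalize $L_j=Z^{1/2}\zeta_j$, so that $c_0=1$. In
\eqref{eq:bumps} we take $\eta$ to be a small absolute constant, so that
$A\le1$ and the measures $\nu_j^g$ are supported as in
Lemma~\ref{lem:incidence}. In particular $m$ is now a fixed function. Choose
a sign, and form the measures $\nu_j^g$ with the lengths $L_j\pm A$. Define
a finite measure on $\R$ by
\[
\BB(E)=\int_{\gmg}(\nu_1^g\times\nu_2^g)\{(p,q):\log(q\wedge p)\in E\}\,dg,
\]
and put $b=4L_1L_2m(1)/V$. By Lemma~\ref{lem:cross}, and since
$m=m(1)(1+O(\rho))$ on $[1,e^\rho]$, it suffices to show for both signs that
\begin{equation}\label{eq:goal}
\BB([0,\rho])=b\rho\bigl(1+O(\rho+(Z\rho^3)^{-\kappa})\bigr).
\end{equation}

Let $\psi$ be a smooth even probability density on $[-1,1]$, and let
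$\psi_\sigma(\tau)=\sigma^{-1}\psi(\tau/\sigma)$. Suppose
$|\tau|,\sigma\le\frac12$. For an interval
$J\subset[\tau-\sigma,\tau+\sigma]$, Lemmas \ref{lem:cross} and
\ref{lem:coarse} give
\[
\BB(J)=b\bigl(|J|+O(\sigma|\tau|+\sigma^2+Z^{-\kappa_1})\bigr).
\]
Here we used that changing $L_j$ by $O(1)$ is a relative change of
$O(Z^{-1/2})$. Integration by parts gives
\begin{equation}\label{eq:low}
\BB*\psi_\sigma(\tau)=b\bigl(1+O(|\tau|+\sigma+Z^{-\kappa_1}/\sigma)\bigr).
\end{equation}

Next we pass to a finer scale. Lemma~\ref{lem:incidence}, the
Cauchy--Schwarz inequality on $\gmg$ and Lemma~\ref{lem:pairs} show that for
$k\ge1$,
\begin{align*}
\int_{k\le|\lambda|\le2k}|\widehat\BB(\lambda)|\,d\lambda
&\ll k^{3/2}\prod_{j=1,2}(L_j^2k^{-2}+L_j\zeta_j)^{1/2}\\
&\ll b\,(k^{-1/2}+k^{3/2}Z^{-1/2}).
\end{align*}
Lemma~\ref{lem:pairs} also gives $|\widehat\BB|\le\BB(\R)\ll b$, which we
use for $|\lambda|\le1$. If $0<\vre\le\sigma$, then
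\[
|\widehat\psi(\vre\lambda)-\widehat\psi(\sigma\lambda)|
\ll\min\bigl(\sigma|\lambda|,\,1,\,(\vre\lambda)^{-2}\bigr).
\]
Fourier inversion and summation over dyadic $k$ therefore give
\begin{equation}\label{eq:high}
\|\BB*\psi_\vre-\BB*\psi_\sigma\|_\infty
\ll b\bigl(\sigma^{1/2}+(Z\vre^3)^{-1/2}\bigr).
\end{equation}

Take $\vre=\rho(Z\rho^3)^{-1/6}$ and $\sigma=\max(\vre,Z^{-\kappa_1/2})$.
Then $Z\vre^3=(Z\rho^3)^{1/2}$ and $\sigma\le(Z\rho^3)^{-\kappa_1/3}$. With
$\kappa=\kappa_1/6$, \eqref{eq:low} and \eqref{eq:high} yield
\[
\BB*\psi_\vre(\tau)=b\bigl(1+O(\rho+(Z\rho^3)^{-\kappa})\bigr)
\qquad(|\tau|\le2\rho).
\]
The number $\BB([0,\rho])$ lies between the integrals of this function over
$[\vre,\rho-\vre]$ and over $[-\vre,\rho+\vre]$. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorems \ref{thm:cocompact} and \ref{thm:general}}

For a cocompact lattice $\zeta$ is bounded, so it is enough to prove
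Theorem~\ref{thm:general}. Put $\theta=Q^{-1/12}$ and $\rho=\theta r$.
Identify $\R^2$ with $\mathbb C$, and consider the trapezoid
\[
R=\{c(1+ix):1\le c\le e^\rho,\ |x|\le\rho\}.
\]
We first count points of the cloud in $wR$, for $w$ within $O(\rho)$ of $B$.
As $Q$ is large, all such $w$ lie in a fixed compact subset of $\PP$.

Take $g_1=\Psi(u)$, $g_2=\Psi(w)\omega_1^{-1}$, $c_0=1$ and
$L_2=\rho|w|^2$. The columns of $g_2$ are $-iw/|w|^2$ and $w$. So by
\eqref{eq:bruhat},
\[
\gamma u\in wR\quad\Longleftrightarrow\quad
1\le c(\gamma)\le e^\rho\ \text{ and }\ |s_2(\gamma)|\le L_2 .
\]
For such $\gamma$ the matrix
$y=\gamma g_1h_{s_1(\gamma)}=g_2h_{s_2(\gamma)}\omega_{c(\gamma)}$ is
bounded, and
\[
\gamma=yg_1^{-1}-s_1(\gamma)\,y\begin{bmatrix}0&1\\0&0\end{bmatrix}g_1^{-1}.
\]
The first column of $y$ is $\gamma u$, and the second row of $g_1^{-1}$ is
$(-u_2,u_1)$. This gives the norm estimate of \cite[\S2]{MW}:
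\[
\|\gamma\|=|s_1(\gamma)|\,(\gamma u\star u)+O(1).
\]
Hence $N_u(T,wR)$ lies between two values of $\NN_{L_1,L_2}([1,e^\rho])$,
both with
\[
L_1=\frac{T}{w\star u}\bigl(1+O(\rho+1/T)\bigr).
\]
Note that $T\ge Q$.

By \eqref{eq:height}, $\zeta_1\asymp\zeta(u,T)$ and
$\zeta_2\asymp\zeta(w,1/\rho)$. Since $\Psi(v)^{-1}\Psi(w)$ is within $O(r)$
of the identity, its conjugate by $a_{\log(1/r)}$ is bounded. Therefore
\[
\xi(w,1/\rho)\le\theta^{-1}\xi(w,1/r)\ll\theta^{-1}\xi(v,1/r),
\]
and so $\zeta_2\ll\theta^{-2}\zeta(v,1/r)$. It follows that
$Z\rho^3\gg\theta^6Q=Q^{1/2}$. With $\delta=\min(\frac1{12},\frac\kappa2)$,
Proposition~\ref{prop:main} gives
\begin{equation}\label{eq:trap}
N_u(T,wR)=\frac{4T\rho^2|w|^2}{V\,(w\star u)}\bigl(1+O(Q^{-\delta})\bigr).
\end{equation}

The measure $dw/|w|^2$ is invariant under multiplication and inversion. So
for each $p\in\PP$ the set $\{w:p\in wR\}$ has measure
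\[
\int_R\frac{dz}{|z|^2}=2\rho\arctan\rho=2\rho^2(1+O(\rho)).
\]
For bounded $p$ or $w$, the relation $p\in wR$ implies $|p-w|\le C_1\rho$
with $C_1\ll1$. Thus $N_u(T,B)$ lies between the two numbers
\[
\frac1{2\rho\arctan\rho}\int_{B(v,\,r\pm C_1\rho)}N_u(T,wR)\,\frac{dw}{|w|^2}.
\]
Inserting \eqref{eq:trap}, and using $\rho/r=\theta\le Q^{-\delta}$, we
obtain the theorem. \qed

\begin{proof}[Proof of Corollary \ref{cor:cocompact}]
If $Tr^4$ is a large constant, the main term in Theorem~\ref{thm:cocompact}
exceeds the error. This proves (1), uniformly for $u,v$ in a compact set.

For (2), lift the midpoint of the arc and an arbitrary target to elements
$g_1$ and $g=\Psi(v)h_t$ of a fixed compact subset of $G$. Let $u=g_1e_1$,
and take $\gamma$ from (1). There is $s$ with
$\gamma g_1h_s=\Psi(\gamma u)h_t$, and $|s|\ll\|\gamma\|\le T$. This point is
within $O(T^{-1/4})$ of $g$. It remains to multiply $T$ by a suitable
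constant.
\end{proof}

\section{Diophantine properties}\label{sec:dioph}

Let $\Gamma$ be non-uniform. Choose finitely many $b_j\in G$ such that the
points $b_j\infty$ represent the distinct cusps and
$b_jh_1b_j^{-1}\in\Gamma$. Put $\Lambda_j=\Gamma b_je_1$ and
$\Lambda=\bigcup_j\Lambda_j$. For $\SL(2,\Z)$ we take $\Lambda$ to be the
set of primitive vectors. For each $x\in\Lambda$, the map
\[
n_x:w\mapsto w+(x\wedge w)x
\]
belongs to $\Gamma$.

The decomposition of $\Gamma\backslash\mathbb H$ into a compact part and
disjoint cusps has the following standard consequences. The set $\Lambda$ is
closed and discrete in $\R^2$. Two of its vectors either agree up to sign or
satisfy $|x\wedge y|\gg1$. Finally,
\begin{equation}\label{eq:short}
\min_{x\in\Lambda}|g^{-1}x|\asymp\xi(g)^{-1/2}.
\end{equation}
For $T\ge1$ write
\begin{equation}\label{eq:coords}
x_{u,T}=(\Psi(u)a_{\log T})^{-1}x
=\Bigl(T^{-1/2}\frac{\langle x,u\rangle}{|u|^2},\ T^{1/2}\,u\wedge x\Bigr).
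\end{equation}
Then \eqref{eq:short} says that
$(T/\xi(u,T))^{1/2}\asymp\min_x\max(|x|,T|x\wedge u|)$. Hence $u$ is
$\beta$-diophantine if and only if $|x\wedge u|\ge c|x|^{1-\beta}$ for some
$c>0$ and all $x\in\Lambda$.

The next lemma is the construction of \cite[\S4]{LN} in invariant form.

\begin{lem}\label{lem:LN}
Let $u,v\in\Omega$ and $x,y\in\Lambda_j$. Suppose that
$\sigma=|x\wedge u|$ is positive and $\sigma|y|\ll1$. Then some
$\gamma\in\Gamma$ satisfies
\[
0<|\gamma u-v|\ll\frac{|y\wedge v|}{|y|}+\sigma|y|,\qquad
\|\gamma\|\ll\frac{|x|+|y|}\sigma .
\]
\end{lem}

\begin{proof}
Take $\gamma_0\in\Gamma$ with $\gamma_0x=y$. The points $n_y^k\gamma_0u$,
$k\in\Z$, form a progression of step $\sigma|y|$ on the line
$\{w:y\wedge w=x\wedge u\}$. This line passes within
$(|y\wedge v|+\sigma)/|y|$ of $v$, and $|y|\gg1$. So a suitable
$\gamma=n_y^k\gamma_0$ satisfies the first estimate. The second follows from
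$|\gamma u|\ll1$ and the identity
$(x\wedge u)\,\gamma w=(w\wedge u)\,y+(x\wedge w)\,\gamma u$.
\end{proof}

To apply it we must be able to find vectors in a prescribed orbit.

\begin{lem}\label{lem:long}
For every $g\in G$, every $j$ and each $l\in\{1,2\}$, there is
$y\in\Lambda_j$ with $|g^{-1}y|\asymp|(g^{-1}y)_l|\asymp\xi(g)^{1/2}$.
\end{lem}

\begin{proof}
Let $z$ attain the minimum in \eqref{eq:short}, and write $\xi=\xi(g)$.
Since $\Lambda$ consists of finitely many orbits, none contained in a line,
there is $y_0\in\Lambda_j$ with $|z\wedge y_0|\asymp1$. The points
$g^{-1}n_z^ky_0$ form a progression of step $\asymp\xi^{-1/2}$ on a line at
distance $\asymp\xi^{1/2}$ from the origin. Choose two of them of norm
$O(\xi^{1/2})$, at distance $\asymp\xi^{1/2}$ from each other. Their
determinant has size $\asymp\xi$, so one of them has $l$-th coordinate of
size $\gg\xi^{1/2}$.
\end{proof}

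Say that $x\in\Lambda$ is a \emph{source of size $X$ at time $T$} if
$|x_{u,T}|\asymp|(x_{u,T})_2|\asymp X$. Say that $y\in\Lambda$ is a
\emph{target of size $Y$ at time $K$} if
$|y_{v,K}|\asymp|(y_{v,K})_1|\asymp Y$. By \eqref{eq:coords}, these imply
\begin{equation}\label{eq:sizes}
|x\wedge u|\asymp\frac X{T^{1/2}},\quad |x|\ll XT^{1/2},\qquad
|y|\asymp YK^{1/2},\quad\frac{|y\wedge v|}{|y|}\ll\frac1K .
\end{equation}
Lemma~\ref{lem:long} provides, in every orbit, a source of size
$\xi(u,T)^{1/2}$ and a target of size $\xi(v,K)^{1/2}$. We call these
\emph{long}. A long target has $|y|\ll K$, because $\xi(v,K)\ll K$.

\begin{lem}\label{lem:times}
If $\Gamma u$ is dense, there are arbitrarily large $K$ admitting both a
source of size $\xi(u,K^3)^{-1/2}$ at time $K^3$ and a target of size
$\xi(v,K)^{-1/2}$ at time $K$.
\end{lem}

\begin{proof}
Fix $\vre_0>0$ so small that, for any $g$, two vectors of $g^{-1}\Lambda$ in
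the open square $U=(-\vre_0,\vre_0)^2$ agree up to sign. Put
\[
I_x=\{k\in\R:x_{u,e^{3k}}\in U\},\qquad J_y=\{k\in\R:y_{v,e^k}\in U\},
\]
using formula \eqref{eq:coords} for all times. Up to sign, each of these is
a family of disjoint open intervals. Every $I_x$ is bounded above, since $u$
is not parallel to $x$. On a bounded interval of either family, the first
coordinate of the corresponding vector is the larger in absolute value
before the midpoint, and the second is the larger after it.

Call $k$ \emph{bad for $u$} if it lies in the open first half of a bounded
$I_x$, and \emph{bad for $v$} if it lies in the open second half of a
bounded $J_y$. Suppose $k$ is large and bad for neither. If $k\in I_x$, then
$x$ is the required source for $K=e^k$, by \eqref{eq:short}. If $k$ lies in
no $I_x$, then $\xi(u,K^3)\asymp1$ and a long source will do. The same
applies to targets, including the case in which $J_y$ is unbounded above,
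where the second coordinate is zero.

Suppose then that every $k\ge k_0$ is bad for $u$ or for $v$. The $I_x$
cannot cover a half-line, so there are arbitrarily large $k_1$ lying in none
of them. Such a $k_1$ lies in a bounded interval $J_y=(a,b)$, and
$a\ge k_0$ if $k_1$ is large enough. No point of $[a,\frac{a+b}2]$ is bad
for $v$. By connectedness this segment lies in the open first half of a
single $I_x=(a',b')$. Thus $a'<a$ and $a'+b'>a+b$, so $b'>b$. But then
$k_1\in I_x$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:targets}}

Here constants may depend on $u$ and $v$. Suppose that one orbit $\Lambda_j$
contains a source of size $X$ at time $T$ and a target of size $Y$ at time
$K$, and that $XY\ll(T/K^3)^{1/2}$. By \eqref{eq:sizes} and
Lemma~\ref{lem:LN}, there is $\gamma\in\Gamma$ with
\begin{equation}\label{eq:hit}
0<|\gamma u-v|\ll1/K,\qquad\|\gamma\|\ll T+(KT)^{1/2}\,Y/X .
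\end{equation}

(1) Take $K=1/r$, a long source and a long target. The hypothesis says that
$XY\le(T/K^3)^{1/2}$. Since $X\ge1$, we also have $(KT)^{1/2}Y/X\le T$. So
\eqref{eq:hit} gives the first assertion. If $u$ is $\beta$-diophantine, the
hypothesis holds once $T^{2/\beta}r^4$ exceeds a large constant, which gives
the second.

(2) Take $K$ as in Lemma~\ref{lem:times}, with source $x$ and target $y$.
Put $T=K^3$, $\xi_1=\xi(u,T)$ and $\xi_2=\xi(v,K)$. The vectors $x$ and $y$
may lie in different orbits, so we replace one of them.

If $\xi_1\le\xi_2$, replace $x$ by a long source in the orbit of $y$. Then
$XY\le1$ and $Y/X\le1$. If $\xi_2<\xi_1\le K$, replace $y$ by a long target
in the orbit of $x$. Then $XY\le1$ and $Y/X\le K$. In both cases
\eqref{eq:hit} gives
\begin{equation}\label{eq:third}
0<|\gamma u-v|\ll1/K,\qquad\|\gamma\|\ll K^3.
\end{equation}
In the remaining case $\xi_1>K$, and \eqref{eq:sizes} gives $|x|\ll K$ and
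$\sigma=|x\wedge u|\ll K^{-2}$. Put $K'=\sigma^{-1/2}\gg K$, and take a long
target at time $K'$ in the orbit of $x$. Lemma~\ref{lem:LN} gives
\eqref{eq:third} with $K'$ in place of $K$.

The distances in \eqref{eq:third} are positive and tend to zero, so
infinitely many different $\gamma$ occur.

(3) Let $K$ be large and $0<\vre<1$. It suffices to find $\gamma$ with
$|\gamma u-v|\ll_\vre K^{\vre-1}$ and $\|\gamma\|\ll K^{\max(\beta,5)}$. By
Minkowski's theorem there is a primitive vector $x$ with $q=|x|\ll K^2$ and
$\sigma=|x\wedge u|\le K^{-2}$. Lemma~\ref{lem:LN}, with a long target at
time $K$, gives $\gamma$ with
\[
|\gamma u-v|\ll1/K,\qquad\|\gamma\|\ll(q+K)/\sigma .
\]
If $q\le K$, then $\sigma\gg q^{1-\beta}$ gives $\|\gamma\|\ll K^\beta$. If
$q>K$ and $\sigma\ge1/(Kq)$, then $\|\gamma\|\ll Kq^2\ll K^5$.

Suppose finally that $q>K$ and $\sigma<1/(Kq)$. Write $u=\lambda x+u'$ with
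$u'$ orthogonal to $x$, so that $|\lambda|\asymp1/q$ and $|u'|=\sigma/q$.
There is a primitive vector $y$ with $|y-v/\lambda|\ll_\vre q^\vre$. Indeed,
take for its first coordinate a nonzero integer $a$ within $1$ of that of
$v/\lambda$. By inclusion--exclusion and the divisor bound, every interval
of length $C_\vre|a|^\vre$ contains an integer prime to $a$.

Both $x$ and $y$ are first columns of matrices in $\SL(2,\Z)$ of norm
$O_\vre(q)$. So there is $\gamma\in\SL(2,\Z)$ with $\gamma x=y$ and
$\|\gamma\|\ll_\vre q^2\ll K^4$. It satisfies
\[
|\gamma u-v|\le|\lambda y-v|+|\gamma u'|
\ll_\vre q^{\vre-1}+q\sigma\ll K^{\vre-1}.
\]
This completes the proof. \qed

\end{document}
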